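\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{kprop}{Key Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\title{Growth, torsion and generation in permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69, 05C25, 20B30, 20F50}
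\keywords{Cayley graphs, diameter, growth, torsion, harmonic cocycles}

\begin{document}
\begin{abstract}
We show that, in any group, a ball of radius $r$ whose elements have order at most a small power of $r$ either exhausts the group or has more than quasi-polynomially many elements. It follows that every set of generators of $\Alt(n)$ or $\Sym(n)$ gives a Cayley graph of diameter $n^{O(1)}$ once we adjoin a single power of a single word of length $n^{O(1)}$. For the other finite simple groups acting on $n$ points, nothing needs to be adjoined. The conjecture that transitive permutation groups have polynomial diameter is thus reduced to the removal of one exponentiation.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Given a subset $A$ of a group $G$, write $A_r$ for the set of products of at most $r$ elements of $A\cup A^{-1}$. If $G$ is finite and generated by $A$, the least $r$ with $A_r=G$ is the diameter of the Cayley graph $\Gamma(G,A)$. The following problem goes back to the early 1980s.

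\begin{conj}[see \cite{BS92}, \cite{EMST}]
For every transitive group $G\le\Sym(n)$ and every set of generators $A$ of $G$,
\[\diam(\Gamma(G,A))\le n^{C},\]
where $C$ is an absolute constant.
\end{conj}

For $G=\Alt(n)$, this is a case of Babai's conjecture that finite simple groups have diameter $(\log|G|)^{O(1)}$. Helfgott \cite{He} singled out $\Alt(n)$ and $\SL_2(\mathbb{Z}/p\mathbb{Z})$ as the two basic cases of Babai's conjecture, and settled the second. His theorem was extended to all groups of Lie type of bounded rank in \cite{BGT1} and \cite{PS}.

For $\Alt(n)$, Helfgott and Seress \cite{HS} proved the bound $\exp(O((\log n)^4\log\log n))$. Polynomial bounds are known for random generators \cite{BH}, and for sets $A$ containing a non-trivial element that moves at most $0.63n$ points (\cite{BBS}, \cite{BGH}). The difficulty is to find any element of a special kind among the short words in an arbitrary $A$.

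For simple classical groups with natural module $V$, Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ} proved the bound $|V|^{O((\log\dim V)^2)}$. Eberhard, Maini, Sabatini and Tracey \cite{EMST} have recently shown that the conjecture above is equivalent to two statements taken together: a bound $n^{O(1)}$ for $\Alt(n)$, and a bound $|V|^{O(1)}$ for classical groups.

\subsection{Results}
We prove the second statement, and the first up to one exponentiation.

\begin{main}
There is an absolute constant $C$ with the following property. Let $G\le\Sym(n)$ be a non-abelian simple group or $\Sym(n)$ itself. Let $A$ be any set of generators of $G$.
\begin{enumerate}
\item[(a)] There are $g\in A_{n^C}$ and an integer $j$ such that $\diam(\Gamma(G,A\cup\{g^j\}))\le n^C$.
\item[(b)] If $G$ is neither alternating nor symmetric, then $\diam(\Gamma(G,A))\le n^C$.
\end{enumerate}
\end{main}

Part (a) falls short of the conjecture for $\Alt(n)$, since we do not show that $j$ can be taken to be of polynomial size. What we show is that either $A_{n^C}=G$ or $A_{n^C}$ contains an element of order larger than any prescribed power of $n$ (Thm.~\ref{thm:dich}; here $C$ depends on the power). Hence it is now enough to prove the conjecture for sets of generators of $\Alt(n)$ containing such an element. By part (b), the conjecture holds for all transitive groups whose alternating composition factors have bounded degree (Cor.~\ref{cor:trans}).

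Both parts come from a statement about arbitrary groups.

\begin{kprop}
For every $a\geq1$ there is a $c>0$ such that the following holds. Let $G$ be a group generated by a finite set $A$, and let $r\geq1$. Assume that
\[|A_r|\le\exp((\log r)^a),\]
and that every element of $A_r$ has order at most $r^c$. Then $A_r=G$.
\end{kprop}

What matters for the applications is that the hypotheses concern one radius only, that $a$ is arbitrary, and that the orders may be as large as a power of $r$.

\subsection{Techniques}
We use neither a product theorem nor, except to list the groups in part (b), the classification of finite simple groups. The starting point is the proof of Gromov's theorem \cite{Gr} by harmonic maps (\cite{Kl}, \cite{ST}), in the entropic form due to Ozawa \cite{Oz}; see also \cite{EK}, \cite{BDKY} and \cite{EO}. In \S\ref{sec:ent} we obtain from a counterexample an action by isometries on a Euclidean space of dimension $d\le(\log r)^{O(1)}$. In this action the random walk diffuses, although every short word is nearly of finite order.

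Such an action should be impossible, by the theorems of Jordan and Schur. Their usual proofs, however, lose a factor exponential in $d$, and we can only afford a power of $r$. Two arguments take their place.

The first (\S\ref{sec:count}) uses Molien's series and a rank bound to show that a system of nearly periodic $d\times d$ orthogonal matrices has about $m^{O(d)}$ elements, where $m$ bounds the periods. A volume argument gives only $m^{O(d^2)}$. This forces the random walk to spread into new dimensions at every scale.

The second (\S\S\ref{sec:stab}--\ref{sec:none}) shows that it cannot do so. Such spreading either makes the action so rigid that Jordan's commutator argument applies, or lets us produce too many group elements by steering a path so as to enclose prescribed areas.

The passage to permutation groups (\S\ref{sec:conc}) adapts Babai's splitting argument \cite{Ba}, in the form given to it for sets in \cite{HS}.

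\subsection{Work to do}
The obvious task is to remove the exponentiation. The sets of generators that remain have a short word whose points are spread among many different cycle lengths (Cor.~\ref{cor:left}).

One would also like to replace $\exp((\log r)^a)$ by $\exp(r^c)$ in the key proposition. The argument in \S\ref{subs:rigid} needs $\log r$ to exceed a power of $\log d$, and so it does not reach that far. We argue by contradiction along sequences, and do not compute any constants.

\subsection{Further remarks}
Results at a single radius follow from the work of Hrushovski \cite{Hr} and of Breuillard, Green and Tao \cite{BGT2} when $|A_r|\le r^{O(1)}$, and from that of Shalom and Tao \cite{ST} when $|A_r|\le r^{(\log\log r)^c}$. Those works also treat groups without torsion, about which the key proposition says nothing.

\section{Background and preliminaries}
\subsection{General notation}
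Until the end of \S\ref{sec:none}, all objects depend on an integer $m$ tending to infinity along a sequence, and statements are meant for large $m$. We pass to subsequences freely. A statement proved for all sequences of data holds uniformly in the data, since we may choose the worst instance for each $m$.

Put $\ell=\log m$. We write $x\lesssim y$ or $x=\tO(y)$ if $|x|\le\ell^{O(1)}y$. A {\em scale} is a number $M$ such that
\[(\log M)/\ell\to\infty,\qquad \log M=\ell^{1+o(1)}.\]
We write $M\prec M'$ if $\log M'/\log M\to\infty$. There is a scale below any given scale, and between any two scales $M\prec M'$. Fixed positive powers of scales are scales. We omit integer parts, and $c$ denotes a positive constant that may change.

Vector spaces are real Euclidean spaces. We write $\|\cdot\|$ for the operator norm, and $|\cdot|$ for the norm of a vector and the Hilbert--Schmidt norm of an operator. A subspace is identified with the orthogonal projection onto it.

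The letter $F$ denotes a free group, and $S$ the set of its free generators and their inverses. Elements of $F$ are called words. {\em Unless we say otherwise, all dimensions and all cardinalities $|S|$ are $\lesssim1$.}

\subsection{Random walks}
Let $s$ be a random word, equal to $1$ with probability $1/2$ and otherwise uniform in $S$. Let $X_n=s_1\cdots s_n$ be a product of further independent copies of $s$. In an orthogonal representation of $F$, put $T=\E\,s$, so that $0\le T\le1$. For a vector $x$, put
\[\nabla x(g)=gx-x,\qquad \|\nabla x\|^2=\E|sx-x|^2=2\langle(1-T)x,x\rangle .\]
We call $x$ {\em $\theta$-invariant} if $\|\nabla x\|\le\theta$. The same notation applies to operators and subspaces, on which $F$ acts by conjugation. By the spectral theorem,
\begin{equation}\label{eq:heat}
\|\nabla T^nx\|\le|x|/\sqrt n,\qquad |T^nx-x|^2\le\E|X_nx-x|^2\le n\|\nabla x\|^2 .
\end{equation}
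An event holds {\em typically} if it fails with probability at most $e^{-c\ell^2}$. Azuma's inequality, applied to the martingale $X_jT^{n-j}x$, shows that typically
\begin{equation}\label{eq:azuma}
|X_nx-x|\lesssim\sqrt n\,\|\nabla x\| .
\end{equation}

Let $B$ be self-adjoint, and let $P$ be the spectral projection for a set of eigenvalues at distance at least $\delta$ from the others. Writing commutators in an eigenbasis, we see that $\|\nabla P\|\le\|\nabla B\|/\delta$. To {\em cut} $B$ in an interval $I$ is to take $P=1_{B>t}$, with $t$ in the largest gap of the spectrum in $I$. Then $\|\nabla P\|\lesssim\|\nabla B\|/|I|$.

We will also need the matrix Hoeffding inequality \cite[Thm.~1.3]{Tr}, in the following form. If $Y_i$ are independent symmetric random matrices of mean zero with $Y_i^2\le B_i$ for fixed $B_i$, then
\begin{equation}\label{eq:hoef}
\Big\|\sum Y_i\Big\|\le(\log\ell)\Big\|\sum B_i\Big\|^{1/2},
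\end{equation}
except with probability smaller than any power of $1/\ell$.

The next lemma is the usual argument of maximal volume.

\begin{lem}\label{lem:vol}
Any finite set $A$ of orthogonal maps of $V$ has a subset $A'$ with at most $\dim V$ elements such that $|ax-x|\le\dim V\cdot\max_{a'\in A'}|a'x-x|$ for all $a\in A$ and $x\in V$.
\end{lem}
\begin{proof}
Among the vectors $(a-1)^*v$ with $a\in A$ and $|v|\le1$, choose a basis of their span having maximal volume. By Cramer's rule, all the others are combinations of the basis with coefficients in $[-1,1]$.
\end{proof}

\subsection{Periodic actions}
An {\em action} is an action of $F$ by isometries $x\mapsto\rho(g)x+\beta(g)$. Thus $\beta(gh)=\beta(g)+\rho(g)\beta(h)$. The action is {\em linear} if $\beta=0$. We put $\|g-g'\|=\|\rho(g)-\rho(g')\|+|\beta(g)-\beta(g')|$. Since $s$ and $s^{-1}$ have the same law, every vector $x$ satisfies
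\begin{equation}\label{eq:parts}
\E\langle\beta(s),x-\rho(s)x\rangle=2\langle\E\beta(s),x\rangle .
\end{equation}

\begin{defn}
Let $L$ be a scale. An action is {\em $L$-periodic} if for every word $g$ of length at most $L$ there is a $q$ with $1\le q\le m$ and $\|g^q-1\|\le1/L$. It is a {\em model of quality $L$} if, in addition,
\[\E|\beta(s)|^2=1,\qquad|\E\beta(s)|\le1/L .\]
\end{defn}

Recall that the dimension and the number of generators of a model are $\lesssim1$. Most of the paper is devoted to the following.

\begin{thm}\label{thm:none}
There are no models.
\end{thm}

Consider an $L$-periodic action. If $\|\rho(g)-1\|\le1/m$ and $q\le m$, the operator $\sum_{i<q}\rho(g)^i$ has a bounded inverse, and so $\|g-1\|\ll\|g^q-1\|$. Hence, for words of length at most $L/2$,
\[\|\rho(g)-\rho(g')\|\le1/m\quad\Longrightarrow\quad\|g-g'\|\ll1/L .\]
The condition on the left is therefore an equivalence relation $g\sim g'$, compatible with products and inverses. We will speak of its {\em classes}. By a volume argument, there are at most $m^{O(d^2)}$ of them in dimension $d$.

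If the action is linear, we may expand $\langle g^qv-v,v'\rangle=\sum_{i<q}\langle gv-v,g^{-i}v'\rangle$. For unit vectors $v,v'$, this gives
\begin{equation}\label{eq:second}
|\langle gv-v,v'\rangle|\le m\,|gv-v|\,|gv'-v'|+1/L .
\end{equation}

Finally, let $P$ be a $1/M$-invariant subspace, where $M\le L$ is a scale, and assume $\E|\beta(s)|^2\le1$. The {\em compression} to $P$ is the action in which a free generator $s$ has translation part $P\beta(s)$, and has as its linear part the orthogonal factor in the polar decomposition of $P\rho(s)P$. By induction, a word $g$ of length $n$ acts in the compression by $\rho(g)|_P$ and $P\beta(g)$, up to errors $\tO(n^2/M)$. In particular, the compression is $M^c$-periodic. No bound on $|S|$ is needed here if the action is linear and every generator moves $P$ by at most $1/M$. If we start from a model and $\E|P\beta(s)|^2\gtrsim1$, then the compression, rescaled, is a model of quality $M^c$.

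\section{Entropy and dimension}\label{sec:ent}
For an action with $\E|\beta(s)|^2=1$, put
\[C=\E\,\beta(s)\otimes\beta(s),\qquad\lambda(n)=\|T^nC\| .\]
The function $\lambda$ is non-increasing and at least $1/\dim V$. One may think of $1/\lambda(n)$ as the number of directions in which the walk diffuses at time $n$.

\subsection{Few elements, few directions}
The next two lemmas are a quantitative form of an argument in \cite{Oz}. In this subsection the dimension may be any finite number.

\begin{lem}\label{lem:info}
Suppose the words of length at most $N$ are divided into at most $e^h$ classes, in such a way that left multiplication by a generator preserves both equivalence and inequivalence. Let $u$ be a vector-valued function constant on classes. Put
\[\Phi_n=\langle u(sX_n),u(s)\rangle,\qquad\Phi_n'=\langle u(X_{n+1}),u(s)\rangle .\]
If $\E\Phi_n-\E\Phi'_n\geq1/2$ and $\E\Phi_n^2+\E\Phi_n'^2\ll n_0+\lambda n$ for all $n<N$, then
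\[h\gg\lambda^{-1}\log(1+\lambda N/n_0).\]
\end{lem}
\begin{proof}
Let $H_n$ be the entropy of the class of $X_n$. Let $\pi$ be the joint law of $s$ and the class of $sX_n$, and $\pi'$ the product of its marginals. The relative entropy of $\pi$ with respect to $\pi'$ is $H_{n+1}-H_n$, and it is at least $\sum(\sqrt\pi-\sqrt{\pi'})^2$. By Cauchy--Schwarz,
\[(\E\Phi_n-\E\Phi_n')^2\le2(H_{n+1}-H_n)(\E\Phi_n^2+\E\Phi_n'^2).\]
Hence $H_{n+1}-H_n\gg1/(n_0+\lambda n)$. Sum over $n<N$.
\end{proof}

\begin{lem}\label{lem:oz}
Let $M\prec L$. Consider an action with $\E|\beta(s)|^2=1$ and $|\E\beta(s)|\le1/L$. Suppose the words of length at most $M^2$ are divided into classes as in Lemma~\ref{lem:info}, with $h\lesssim1$, and that $\beta$ varies by $O(1/L)$ on each class. Then $\lambda(M)\gg(\log M)/h$.
\end{lem}
\begin{proof}
Let $u$ be the value of $\beta$ at a representative of the class. Up to negligible errors, $\beta(X_n)=\sum_{j<n}\rho(X_j)\beta(s_{j+1})$ is a martingale. Hence
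\[\E\langle\beta(X_n),\beta(s)\rangle^2=\sum_{j<n}\tr(C\,T^jC)+o(1)\le M+n\lambda(M)+o(1).\]
Moreover, $\langle\beta(sX_n),\beta(s)\rangle=|\beta(s)|^2-\langle\beta(X_n),\beta(s^{-1})\rangle$. So Lemma~\ref{lem:info} gives $h\gg\lambda^{-1}\log(1+\lambda M)$ with $\lambda=\lambda(M)$. Since $h\lesssim1$, we must have $\lambda>M^{-1/2}$, and the claim follows.
\end{proof}

\begin{lem}\label{lem:dense}
Let $C\geq0$ have trace at most $1$, and let $\lambda=\|T^nC\|\gtrsim1$. Then there is a non-zero $\tO(n^{-1/2})$-invariant subspace $P$ such that
\[\tr(PC)\geq\tfrac12\lambda\dim P,\qquad P\le4\lambda^{-2}\,T^{2n}C .\]
In particular, $\dim P\le2/\lambda$.
\end{lem}
\begin{proof}
Let $v$ be a top unit eigenvector of $T^nC$, and let $B=T^n(v\otimes v)$. Then $\tr B=1$, $\tr(BC)=\lambda$, $\|\nabla B\|\le n^{-1/2}$ and $B\le\lambda^{-1}T^{2n}C$. For $P_t=1_{B>t}$,
\[\int_0^1\big(\tr(P_tC)-\tfrac12\lambda\tr P_t\big)\,dt=\lambda/2 .\]
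The integrand is at most $1$. It is therefore positive on a subset of $[\lambda/4,1]$ of measure at least $\lambda/4$. As $B$ has at most $4/\lambda$ eigenvalues in that range, the integrand is positive on a spectral gap of length $\gg\lambda^2$. Take $t$ there.
\end{proof}

\subsection{From slow growth to models}
In the next lemma, $S$ may be any finite set.

\begin{lem}\label{lem:close}
Let $M\prec L$. Let $\sim$ be an equivalence relation on the words of length at most $L$, compatible with products and inverses, and having at most $e^h$ classes, where $h\lesssim1$. Suppose that every word $g$ of length at most $L/m$ satisfies $g^q\sim1$ for some $1\le q\le m$. Suppose also that there is no model of dimension $O(h/\ell)$.

Then there is a homomorphism of $F$ onto a finite group, each element of which is the image of a word of length at most $M$, such that words of length at most $L/2$ have the same image if and only if they are equivalent.
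\end{lem}
\begin{proof}
The length of a class is the least length of a word in it. It is enough to show that no class has length $M+1$, for then the classes of length at most $M$ form the required group.

Suppose first that $|S|\lesssim1$ and that some class has length $M+1$. Each free generator acts on the set of classes as a partial bijection. Extend it to a permutation, and let $V$ be the resulting permutation representation. Put $x_n=T^n\delta_1$. For $n\le M$, the function $x_n$ is at least $e^{-h}$ on some class of length at most $M$, and vanishes on a class of length $M+1$. Hence $\|\nabla x_n\|^2\gtrsim e^{-2h}M^{-2}$. Since
\[\|\nabla x_n\|^2-\|\nabla x_{n+1}\|^2\geq2|(1-T)x_n|^2,\]
some $n<M$ satisfies $|(1-T)x_n|^2\lesssim\|\nabla x_n\|^2/M$. Thus $\beta=\nabla x_n/\|\nabla x_n\|$ has $|\E\beta(s)|\le M^{-1/3}$.

Take $M_0\prec M$. Lemma~\ref{lem:oz} gives $\lambda(M_0)\gg\ell/h$. Lemma~\ref{lem:dense} then gives an $M_0^{-1/3}$-invariant subspace $P$ of dimension $O(h/\ell)$ with $\tr(PC)\gtrsim1$, consisting of functions supported on classes of length at most $2M$. If $g$ has length at most $M$ and $g^q\sim1$, then $g^q$ fixes $x_n$ and every element of $P$. So the compression to $P$ is a model, contrary to assumption.

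For general $S$, what we have proved applies to every set of at most $2h+2$ free generators. Choose generators one at a time, each outside the finite group of classes generated by the previous ones. The order of that group at least doubles each time. After at most $2h$ steps it contains the class of every generator, and we are done.
\end{proof}

\subsection{Linear parts near the identity}
Lemma~\ref{lem:o\hspace{0pt}z} counts whole isometries. In a model, it suffices to count their linear parts at a fixed resolution.

\begin{lem}\label{lem:jordan}
Consider a model of quality $L$, and let $M\prec L$. Suppose that the linear parts of the words of length at most $M$ can be covered by $e^h$ sets of diameter $1/10$ in operator norm. Then $\lambda(\sqrt M)\gg(\log M)/h$.
\end{lem}
\begin{proof}
We may assume $h\lesssim1$. Write $\approx$ for equality up to $M^{O(1)}/L$. Call a word $g$ {\em small} if it has length at most $3M$ and $\|\rho(g)-1\|\le1/10$.

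We first show that small words $g,g_0$ commute up to $\approx$, by the argument of Frobenius. Put $g_{j+1}=g_jgg_j^{-1}g^{-1}$. Then $\|\rho(g_j)-1\|\le5^{-j}/10$, and so $g_j\sim1$ for some $j\le\ell$. Suppose $g_{j+2}\sim1$. Then $g$ nearly commutes with $g_jgg_j^{-1}$. Let $g^q\approx1$. For $\zeta^q=1$, consider the near-projections
\[p=\frac1q\sum_{i<q}\zeta^{-i}\rho(g)^i,\qquad p'=\rho(g_j)\,p\,\rho(g_j)^{-1}.\]
They nearly commute, so $(p-p')^3\approx p-p'$. As $\|p-p'\|\le1/5$, we get $p\approx p'$. This holds for all $\zeta$, whence $g_{j+1}\sim1$. By descending induction, $g_1\sim1$.

Regard isometries as matrices of size $\dim V+1$. For $g$ small, $E_g=q^{-1}\sum_{i<q}g^i$ is a near-idempotent, whose linear part is nearly an orthogonal projection. Choose small words $a_1,a_2,\dots,a_j$, with $a_i$ of length at most $2M+2i$, for as long as the rank of the linear part of $E=E_{a_1}\cdots E_{a_j}$ can be made to drop. When we stop, $E_gE\approx E$ for all small $g$ of length at most $2M+2j+2$. Indeed, $E-E_gE$ is a near-idempotent with negligible linear part, and so its square is negligible.

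This applies to the conjugates of the $a_i$ by generators. It follows that $sEs^{-1}\approx E$ for all $s\in S$. Write $E(x)\approx Px+x_0$, with $P$ an orthogonal projection and $|x_0|\le M^{O(1)}$. Then $(1-P)\beta(s)\approx x_0-\rho(s)x_0$. By \eqref{eq:parts}, $(1-P)\beta(s)\approx0$.

The compression to $P$ is thus a model with essentially the same $\lambda(\sqrt M)$. In it, all small words of length at most $2M$ are equivalent to $1$. Its words of length at most $M$ therefore fall into at most $e^h$ classes. Apply Lemma~\ref{lem:oz}.
\end{proof}

\section{Counting nearly periodic matrices}\label{sec:count}
\subsection{A smallest model}
Assume from now on that Theorem~\ref{thm:none} is false. Let $\alpha$ be the infimum of the exponents $a$ such that, along some sequence, there is a model of dimension at most $\ell^a$. Put
\[\Lambda=\ell^{1/1000},\qquad D=\ell^{\alpha+1/2000},\]
and fix a sequence along which there is a model of dimension at most $D$. Along no subsequence is there a model of dimension $O(D/\Lambda)$. We call this property {\em minimality}.

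Consider any model, of quality $L$, and let $M\prec L$. By Lemma~\ref{lem:dense} and minimality, $\lambda(M)\le\Lambda/D$. Hence, by \eqref{eq:heat}, every operator $B\geq0$ satisfies
\begin{equation}\label{eq:thin}
\tr(BC)\le\frac\Lambda D\tr B+\sqrt M\,\|\nabla B\| .
\end{equation}
Moreover, any $h$ as in Lemma~\ref{lem:jordan} satisfies
\begin{equation}\label{eq:cover}
h\gg\ell D/\Lambda .
\end{equation}
For a model of dimension at most $D$ we may take $h\ll D^2$. Thus $D\gg\ell/\Lambda=\Lambda^{999}$.

\begin{lem}\label{lem:window}
Consider an $L$-periodic linear action on $V$, where $\dim V\le D$. Let $M\le M'\prec L$ be scales. Suppose that the words of length at most $M$ can be covered by $e^h$ sets of diameter $1/10$. If $\xi_1,\dots,\xi_w$ are orthonormal eigenvectors of $T$ with $1/M'\le\|\nabla\xi_i\|\le1/M$, then
\[w\ll\frac{\Lambda^2h}{\ell D}.\]
\end{lem}
\begin{proof}
The cocycles $b_i=\nabla\xi_i/\|\nabla\xi_i\|$ are orthonormal for $(b,b')=\E\langle b(s),b'(s)\rangle$. Each of their unit combinations defines a model of quality $M$. So does $b/\sqrt w$, where $b=(b_1,\dots,b_w)$ takes values in $V^w$. Let $M_1\prec M$. By Lemma~\ref{lem:jordan}, there is a unit vector $y\in V^w$ such that $A=T^{M_1^2}(y\otimes y)$ satisfies $(Ab,b)\gg w\ell/h$. Here $A\geq0$, $\tr A=1$ and $\|\nabla A\|\le1/M_1$. It suffices to show that $(Ab,b)\ll\Lambda^2/D$.

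Complexify $V$. Call $\sum_i(Pb_i,b_i)$ the {\em weight} of a subspace $P$. Put $\delta=D^{-10}$ and $\theta_j=e^{\Lambda j}/M_1$. Starting with $V$, split one piece at a time, for as long as possible, in such a way that we always have $j$ mutually orthogonal $\theta_j$-invariant pieces of weight at least $\delta$. By minimality each piece has dimension greater than $D/\Lambda$. So we stop with $j<\Lambda$.

Let $P$ be a piece, and let $B$ be a Hermitian contraction on $P$ with $\|\nabla B\|\ll\theta_j$. Group its eigenvalues into clusters of diameter at most $\delta$, separated by gaps of length at least $\delta/D$. Since $P$ cannot be split, at most one cluster has weight $\geq\delta$. Hence there is a scalar by which $B$ acts on all the $Pb_i$, up to errors $O(\sqrt{D\delta})$.

Apply this to the Hermitian and anti-Hermitian parts of $PA_{ii'}P$, where the $A_{ii'}$ are the blocks of $A$. We obtain scalars $a_{ii'}$. Let $G$ be the Gram matrix of the $Pb_i$, and let $b'$ be a unit combination of the $b_i$ with $(Pb',b')=\|G\|$. The matrix with entries $(A_{ii'}Pb',Pb')=\|G\|a_{ii'}+O(D\sqrt{\delta})$ is positive semidefinite. Pairing it with $G/\|G\|$, we get
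\[(APb,Pb)\le(PA'Pb',b')+O(D^{-2}),\qquad\text{where }A'=\sum_iA_{ii}.\]
By \eqref{eq:thin}, applied to the real and imaginary parts of $b'$, the right side is $\ll(\Lambda/D)\tr(PA')+D^{-2}$. Finally, $(Ab,b)\le\Lambda\sum_P(APb,Pb)\ll\Lambda^2/D$.
\end{proof}

\subsection{Molien's series}
In this subsection we consider an $L$-periodic linear action in dimension $t\geq1$, with no bound on $|S|$. Put $\eta=1/L$. Each eigenvalue of a word $g$ of length at most $L$ lies either within $2\eta$ of $1$, or at distance at least $3/m$ from $1$. Let $\rk g$ be the number of eigenvalues of the second kind. It depends only on the class of $g$, and it is subadditive.

\begin{lem}\label{lem:molien}
Let $g,g'$ be independent and identically distributed words of length at most $L/2$. Then $\rk(gg'^{-1})\le t/100$ with probability at least $m^{-8t}$.
\end{lem}
\begin{proof}
Define
\[\chi(g)=\frac1{2\pi i}\oint_{|z|=2}\frac{(z-1)^{t-1}}{\det(z-g)}\Big(\frac{1+z}2\Big)^{m^3}dz .\]
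Then $\chi(1)=1$. Since $\det(z-g)^{-1}=\sum_jz^{-t-j}\tr\Sym^j(g)$, the function $\chi$ is a linear combination of the characters of the symmetric powers of degree at most $m^3$. Hence the kernel $\chi(gg'^{-1})$ has rank at most $m^{7t}$.

Let $r=\rk g$. We replace the contour by two others. The first is the circle $|z-1|=4t\eta$, which contributes at most $4(4mt\eta)^r$. The second consists of the points at distance $m^{-2}$ from the arc $\{|z|=1,\ |z-1|\geq3/m\}$. On it, $|(1+z)/2|\le1-1/(2m^2)$, and so it contributes $O((3m^2)^te^{-m/2})$. Altogether, $|\chi(g)|\le5\eta^{r/2}$.

Let $\nu$ be the law of $g$. The matrix $\sqrt{\nu(g)\nu(g')}\,\chi(gg'^{-1})$ has trace $1$ and rank at most $m^{7t}$. The sum of the squared moduli of its entries is therefore at least $m^{-7t}$. Thus $25\,\E\,\eta^{\rk(gg'^{-1})}\geq m^{-7t}$. As $\eta^{1/100}<m^{-9}$, the claim follows.
\end{proof}

\begin{lem}\label{lem:vector}
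Let $M\prec L$. There is a vector $x$ with $|x|\le m$ such that every word $a$ of length at most $2M$ with $|ax-x|\le1/M$ has $\rk a\le t/10$.
\end{lem}
\begin{proof}
Give each class of length $n\le M^2$ a probability proportional to $e^{-n/M}$. Let $\sigma$ be the law of the class of $gg'^{-1}$, where $g$ and $g'$ are independent with that law. There are at most $m^{O(t^2)}$ classes. Hence, for every set of classes $\mathcal{G}$ and every word $a$ of length at most $2M$,
\begin{equation}\label{eq:shift}
\sigma(a\mathcal{G})\geq e^{-2}\sigma(\mathcal{G})-e^{-M/2}.
\end{equation}

Put $\delta=1/M$ and $r=t/100$. Fix a representative of each class, and define
\begin{align*}
\mathcal{G}_x&=\{g:\rk g\le r,\ |gx-x|\le\delta\},\\
\mathcal{B}_x&=\{g:\rk g\geq5r,\ |gx-x|\le3\delta\}.
\end{align*}
Let $x$ be a standard Gaussian vector. If $\rk g\le r$, the probability that $|x|\le m$ and $g\in\mathcal{G}_x$ is at least $\frac12(\delta/10t)^r$. For any $g$, the probability that $g\in\mathcal{B}_x$ is at most $(3m\delta)^{5r}$. By Lemma~\ref{lem:molien},
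\[\E\,1_{|x|\le m}\,\sigma(\mathcal{G}_x)\geq2\delta^{2r},\qquad\E\,\sigma(\mathcal{B}_x)\le\delta^{4r}.\]
So there is an $x$ with $|x|\le m$ and $\sigma(\mathcal{G}_x)\geq\delta^{2r}+\delta^{-2r}\sigma(\mathcal{B}_x)$.

Let $a$ be as in the statement. By \eqref{eq:shift}, some $g\in\mathcal{G}_x$ has $ag\notin\mathcal{B}_x$. Since $|agx-x|\le2\delta$, this means that $\rk(ag)<5r$. Hence $\rk a\le6r$.
\end{proof}

\subsection{The count}
\begin{prop}\label{prop:count}
Let $A$ be a finite symmetric set of orthogonal maps of $V$, of any size, where $\dim V\le D$. Suppose that the action generated by $A$ is $L$-periodic, and let $M\prec L$. Then $A$ meets at most $M^{5\dim V}$ classes.
\end{prop}
\begin{proof}
Let $M\prec M'\prec L$. We construct symmetric sets $A^{(i)}$ of words of length at most $2^i$ in $A$, and subspaces $V_i$ of codimension $t_i\le2^{-i}\dim V$, such that
\[\|(a-1)|_{V_i}\|\le1/M'\qquad\text{for all }a\in A^{(i)}.\]
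We start with $A^{(0)}=A$ and $V_0=0$, and stop when $t_i=0$. At that point $A^{(i)}$ lies in one class.

Suppose $t_i\geq1$. Apply Lemma~\ref{lem:vector} to the compression of $A^{(i)}$ to $V_i^\perp$. Let $A^{(i+1)}$ consist of the products of two elements of $A^{(i)}$ that move $x$ by at most $M^{-2}$ in the compression. By the pigeonhole principle, $A^{(i)}$ is covered by $(5mM^2)^{t_i}$ translates of $A^{(i+1)}$.

Choose generators from $A^{(i+1)}$ by Lemma~\ref{lem:vol}, and consider their action on $V$. A product of $M$ of them has $\rk\le t_i/10$ in the compression, and nearly fixes $V_i$. Hence $\tr(1-T^M)\le t_i/5+o(1)$. So, in an orthonormal eigenbasis of $T$, at most $t_i/4$ vectors have $\|\nabla\xi\|>M^{-1/5}$.

Lemma~\ref{lem:window} applies with $h\ll t_i^2$. It shows that only $O(\Lambda^2t_i/\ell)\le t_i/4$ vectors of the basis have $M'^{-2}\le\|\nabla\xi\|\le M^{-1/5}$. Let $V_{i+1}$ be spanned by the remaining ones. It has the required property by Lemma~\ref{lem:vol}.

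The number of classes met by $A$ is at most $\prod_i(5mM^2)^{t_i}\le M^{5\dim V}$.
\end{proof}

In particular, for an $L$-periodic action in dimension $d\le D$, and for $M\prec L$,
\begin{equation}\label{eq:count}
\text{the words of length at most $M$ meet at most $\exp(d\,\ell^{1+o(1)})$ classes.}
\end{equation}

\begin{cor}\label{cor:spread}
Consider a model of quality $L$ and dimension at most $D$. If $M\prec M'\prec L$, then $\lambda(M)/\lambda(M')\to\infty$.
\end{cor}
\begin{proof}
Take $P$ from Lemma~\ref{lem:dense} with $n=M'$, and let $d=\dim P$. Let $\lambda_P$ refer to the model obtained by compressing to $P$. Let $M_0\prec M$. By Proposition~\ref{prop:count}, the words of length at most $M^2$ fall into at most $M_0^{5d}$ classes in that model. By Lemma~\ref{lem:oz}, $d\,\lambda_P(M)\gg\log M/\log M_0\to\infty$. On the other hand,
\[\lambda(M)\geq\|P(T^MC)P\|\gg\tr(PC)\,\lambda_P(M)\gg\lambda(M')\,d\,\lambda_P(M).\qedhere\]
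\end{proof}

\section{Stability of almost invariant subspaces}\label{sec:stab}
Corollary~\ref{cor:spread} implies that some large subspace is almost invariant at one scale, but not at a later one. The following proposition will rule this out. Put
\[k=\exp(\ell/\Lambda^{14}).\]
Thus $k$ exceeds every power of $\ell$, while $k=m^{o(1)}$.

\begin{prop}\label{prop:stab}
Consider an $L$-periodic linear action on $V$, where $\dim V\le D$, and let $M\prec L$. Assume the following.
\begin{enumerate}
\item[(i)] No unit eigenvector $x$ of $T$ in $V$ or in $\End(V)$ has $1/k\le\sqrt M\,\|\nabla x\|\le k$.
\item[(ii)] The unit eigenvectors in $V$ with $\sqrt M\,\|\nabla x\|<1/k$ span a space $W$ of dimension $w\le\Lambda^3$.
\item[(iii)] The space $W^\perp$ contains no non-zero $\sqrt{k/M}$-invariant subspace of dimension at most $D/\Lambda^{12}$.
\end{enumerate}
Let $\Pi$ be the projection onto $W^\perp$. Let $Z$ be a symmetric operator with $|Z|=1$ and $TZ=(1-\gamma)Z$, where $M^2\le1/\gamma\prec L$. Then $|\Pi Z\Pi|\le D^{-1/8}$.
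\end{prop}

Suppose, to the contrary, that $A=\Pi Z\Pi$ has $|A|>D^{-1/8}$. The projection $\Pi$ is $\tO(1/(k\sqrt M))$-invariant. By cutting, we deduce from (iii) the following fact.

\smallskip
\noindent$(*)$ {\em Let $B$ be symmetric and $k^{1/3}M^{-1/2}$-invariant, with $\|B\|\lesssim1$ and $\|\Pi B\Pi\|\geq k^{-o(1)}$. Then more than $D/\Lambda^{12}$ eigenvalues of $\Pi B\Pi$ have modulus at least $\frac12\|\Pi B\Pi\|$.}
\smallskip

In particular, $\|A\|\le2\Lambda^6D^{-1/2}$.

\subsection{A rescaled cocycle}
Let $\xi_1,\dots,\xi_w$ be an orthonormal eigenbasis of $W$, and put
\[\theta_a=\|\nabla\xi_a\|,\qquad d_a=\sqrt M(\theta_a+\gamma^2)\le2/k .\]
Let $\Delta$ be the operator that multiplies $\xi_a$ by $d_a$ and is the identity on $W^\perp$. Conjugation by $\Delta$ makes the representation nearly block triangular, much as in Ribet's lemma. Indeed, put
\[f(g)=\Pi g\Delta^{-1}(1-\Pi),\qquad\phi(g)=\max_a|\nabla\xi_a(g)|/d_a .\]
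Then $\Delta g\Delta^{-1}=g+f(g)+\tO(\phi(g)/k)$. Up to the same error, $g$ preserves $W^\perp$ and is the identity on $W$. Note that $\phi(s)\lesssim M^{-1/2}$. Define
\[b(g)=\sigma^{-1}\Delta(gZg^{-1}-Z)\Delta,\]
where $\sigma$ is chosen so that $\E|b(s)|^2=1/M$. Then
\begin{equation}\label{eq:mean}
\E\,b(s)=-\frac tM\,\Delta Z\Delta,\qquad\text{where }t=M\gamma/\sigma .
\end{equation}
This implies $\sigma\geq\gamma$. Hence $b$ is constant on classes, up to errors $\tO(1/(L\gamma))$, which are negligible throughout.

Write $b=p+e+e^*+z$, where $p=\Pi b\Pi$ and $e=\Pi b(1-\Pi)$. We have $b(gh)=b(g)+\tilde g\,b(h)\,\tilde g^*$, with $\tilde g=\Delta g\Delta^{-1}$. Thus, if $\phi(g)\le k$,
\begin{equation}\label{eq:law}
\begin{aligned}
f(gh)&\approx f(g)+gf(h),\\
z(gh)&\approx z(g)+z(h),\\
e(gh)&\approx e(g)+ge(h)+f(g)z(h),\\
p(gh)&\approx p(g)+gp(h)g^{-1}+f(g)(ge(h))^*+ge(h)f(g)^*+f(g)z(h)f(g)^* .
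\end{aligned}
\end{equation}
Here the errors are linear in $b(h)$ and the $\nabla\xi_a(h)/d_a$, with coefficients $\tO(\phi(g)(1+\phi(g))/k)$ that depend only on $g$.

If $s^q\sim1$, the second line gives $qz(s)=\tO(q^2/M)$. From this and \eqref{eq:second},
\begin{equation}\label{eq:zsmall}
|z(s)|\lesssim m/M,\qquad|\langle\nabla\xi_a(s),\xi_{a'}\rangle|\lesssim m\,d_ad_{a'}/M .
\end{equation}

\subsection{Two identities}
Define operators on $W$ by
\[G=M\,\E f(s)^*f(s),\qquad H=M\,\E\,e(s)^*e(s),\qquad Y=M\,\E f(s)^*e(s),\]
and put $\varepsilon^2=\tr H\le1$.

Taking $(g,h)=(s,s^{-1})$ in \eqref{eq:law}, we get
\[p(s)+sp(s^{-1})s^{-1}=f(s)e(s)^*+e(s)f(s)^*+\tO(1/kM).\]
Pair this with $A$, which is $\tO(1/(k\sqrt M))$-invariant, and use \eqref{eq:mean}. The result is $t|A|^2\le\|A\|\sqrt w\,\varepsilon+\tO(1/k)$. By our bounds on $|A|$, $\|A\|$ and $w$,
\begin{equation}\label{eq:drift}
t\le\varepsilon/2+\tO(1/k).
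\end{equation}

Next, put $Z_{aa'}=\langle Z\xi_a,\xi_{a'}\rangle$. The eigenvalue equation gives
\[2\gamma Z_{aa'}=\E\,\big\langle\nabla Z,\ \nabla\xi_a\otimes\xi_{a'}+\xi_a\otimes\nabla\xi_{a'}+\nabla\xi_a\otimes\nabla\xi_{a'}\big\rangle,\]
all cocycles being evaluated at $s$. We have $\nabla Z=\sigma\Delta^{-1}b\Delta^{-1}$. By \eqref{eq:zsmall}, $\Delta^{-1}\nabla\xi_a=d_a(f\xi_a+\tO(m/M))$. With $r=d_a/d_{a'}$, we obtain
\[2tZ_{aa'}=r\,(Y_{aa'}+\tO(1/k))+r^{-1}(Y_{a'a}+\tO(1/k)).\]
The product of two real numbers is at most the square of their mean. Hence $Y_{aa'}Y_{a'a}\le t^2Z_{aa'}^2+\tO(1/k)$, and so $\tr(Y^2)\le t^2+\tO(1/k)$.

By \eqref{eq:zsmall}, $G$ is within $\tO(1/k)$ of the diagonal matrix with entries $\theta_a^2/(\theta_a+\gamma^2)^2$. Such an entry is $1-O(1/k)$ unless $\theta_a\le k\gamma^2$, and in that case $H_{aa}\le2M\gamma d_a^2/\sigma^2\le1/k$. Thus $\tr(GH)=\varepsilon^2+\tO(1/k)$. By \eqref{eq:drift}, we conclude that
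\begin{equation}\label{eq:area}
\tr(GH)-\tr(Y^2)\geq\varepsilon^2/2-\tO(1/k).
\end{equation}

We will also need the values of our cocycles on random words. Put $y=(f,e)$, with values in $\Hom(W,V)^2=V^{2w}$. Apply \eqref{eq:law} with $g=X_j$ and $h=s_{j+1}$, and sum over $j$. The quantities $b(s)$ and $\nabla\xi_a(s)/d_a$ have size $\tO(M^{-1/2})$ and mean $\tO(1/M)$. The means of $y(s)$ and $z(s)$ are $\tO(1/kM)$. By Azuma's inequality and \eqref{eq:zsmall}, we typically have, for all $n\le M$,
\begin{equation}\label{eq:typical}
\begin{gathered}
\phi(X_n)+|b(X_n)|\lesssim\sqrt{n/M},\qquad|z(X_n)|\lesssim1/k,\\
y(X_n)=\sum_{j<n}X_j\,y(s_{j+1})+\tO(1/k),\\
p(X_n)=\sum_{j<n}X_j\,p(s_{j+1})X_j^{-1}+\tO\big((\varepsilon+1/k)\sqrt{n/M}\big).
\end{gathered}
\end{equation}

After passing to a subsequence, either $\varepsilon\geq k^{-o(1)}$ or $\varepsilon\le k^{-c}$. We treat the two cases in turn.

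\subsection{First case: too many areas}
Suppose $\varepsilon\geq k^{-o(1)}$. Put
\[\Sigma=\sum_{j<M}T^j\,\E\,y(s)\otimes y(s).\]
This operator is $\tO(M^{-1/2})$-invariant, and is supported on $(W^\perp)^{2w}$ up to $\tO(1/k)$. By (i), it is within $\tO(1/k)$ of a $\tO(1/(k\sqrt M))$-invariant operator. Hence, by \eqref{eq:azuma}, we typically have $X_M\Sigma X_M^{-1}=\Sigma+\tO(1/k)$. Let $\nu$ be the law of $X_M$ conditioned on this and on \eqref{eq:typical}. Under $\nu$, the vector $y$ has size $\tO(1)$, mean $\tO(1/k)$ and second moment $\Sigma+\tO(1/k)$.

For $x=(f,e)$ and $x'=(f',e')$ in $V^{2w}$, put
\[\omega(x,x')=fe'^*-ef'^* .\]
If $x$ and $x'$ are independent with second moment $\Sigma$, then $\E|\omega(x,x')|^2=2\tr(GH)-2\tr(Y^2)$. This is at least $k^{-o(1)}$, by \eqref{eq:area}. By Cauchy--Schwarz,
\[\sum_{v,v'}|\omega(\Sigma v,\Sigma v')|^2\geq k^{-o(1)},\]
where $v$ and $v'$ run over an orthonormal eigenbasis of $\Sigma$.

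Both $v'\mapsto\sum_v|\omega(\Sigma v,\Sigma v')|^2$ and, for fixed $x'$, $v\mapsto|\omega(\Sigma v,x')|^2$ are $\tO(M^{-1/2})$-invariant quadratic forms. The reason is that $|\omega|$ is unchanged when either argument is moved by $F$. If such a form has norm at least $k^{-o(1)}$, then it has $D/\Lambda^{12}$ eigenvalues of size at least $k^{-o(1)}$: apply $(*)$ to a diagonal block.

Put $J=\Lambda^{27}$, so that $4w^2J\le D/(2\Lambda^{12})$. We can then choose unit vectors $v_1',\dots,v_J'$, and after them subspaces $E_1,\dots,E_J$ of $V^{2w}$ of dimension at least $D/(2\Lambda^{12})$, with the following properties:
\begin{itemize}
\item the column spaces of the $\Sigma v_i'$ are orthogonal to one another, and to the columns of $\Sigma v$ for all $v\in E_1\cup\dots\cup E_J$;
\item $|\omega(\Sigma v,\Sigma v_i')|\geq k^{-o(1)}|v|$ for all $v\in E_i$.
\end{itemize}
Define a linear map on $E_1\oplus\dots\oplus E_J$ by
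\[\Omega(v_1,\dots,v_J)=\sum_i\big(\omega(\Sigma v_i,\Sigma v_i')+\omega(\Sigma v_i,\Sigma v_i')^*\big).\]
The restriction of this operator to the column space of $\Sigma v_i'$ is $\omega(\Sigma v_i,\Sigma v_i')$. So the least singular value of $\Omega$ is at least $k^{-o(1)}$.

We now realize the values of $\Omega$ by words. Put $R=k^{1/10}$. Take $\kappa\gtrsim1$ such that $\kappa|y|\le1/2$ on the support of $\nu$. Given $(v_1,\dots,v_J)$ in the unit ball, form the sequence of {\em controls}
\[v_1,\ v_1',\ -v_1,\ -v_1',\ v_2,\ v_2',\ -v_2,\ -v_2',\ \dots,\]
with each term repeated $R$ times. We build a word in $4JR$ steps. If the current word is $g$ and the current control is $v$, we append a word $h$ chosen with density proportional to $1+\kappa\langle g\,y(h),v\rangle$ with respect to $\nu$. The increment $g\,y(h)$ has conditional mean $\kappa\Sigma v+\tO(R/k)$. By Azuma's inequality, the partial sums of the increments typically stay within $\tO(\sqrt R)$ of a path that goes around $J$ parallelograms, with sides $\kappa R\Sigma v_i$ and $\kappa R\Sigma v_i'$.

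Denote the increments by $(f_i,e_i)$. By \eqref{eq:law} and partial summation, the final word $g$ satisfies
\[p(g)=\sum_{i<i'}(f_ie_{i'}^*+e_{i'}f_i^*)+\tO(R)=\kappa^2R^2\,\Omega(v_1,\dots,v_J)+\tO(R^{3/2}).\]
Hence points of the unit ball at distance at least $R^{-1/4}$ from each other give inequivalent words, of length at most $M^2$. The logarithm of the number of classes is thus
\[\gg J\cdot\frac D{\Lambda^{12}}\cdot\log R\gg\Lambda D\ell .\]
This contradicts \eqref{eq:count}.

\subsection{Second case: too much rigidity}\label{subs:rigid}
Suppose $\varepsilon\le k^{-c}$. Put $u=\sqrt M\,p$ and $C_u=\E\,u(s)\otimes u(s)$. Then $C_u$ is an operator on $\End(V)$ of trace $1-o(1)$. Let $\beta$ be the cocycle for the conjugation action that agrees with $u$ on the free generators. By \eqref{eq:law}, $\beta$ and $u$ differ by $\tO(n^2/\sqrt M)$ on words of length $n\le M^{1/10}$. Hence $\beta$, rescaled, is a model of quality $M^c$. We will compress it to a model that violates \eqref{eq:cover}.

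Apply Lemma~\ref{lem:info} to $u$, with $N=M$ and $n_0=M/\sqrt k$. The eigenvalue equation gives
\[\E\Phi_n-\E\Phi_n'=(1-\gamma)^n\big(\E|u(s)|^2-|\E u(s)|^2\big)=1-o(1).\]
By \eqref{eq:law}, we typically have $\Phi_n=-\langle u(X_n),u(s^{-1})\rangle+\tO(1)$. So, by \eqref{eq:drift} and \eqref{eq:typical}, the second moments are $\ll n_0+n(\|T^{n_0}C_u\|+k^{-c})$. In view of \eqref{eq:count}, the lemma yields
\[\|T^{n_0}C_u\|\geq1/(\Lambda^{15}D).\]
Lemma~\ref{lem:dense} now gives a $\tO(n_0^{-1/2})$-invariant space $E$ of symmetric operators, of dimension $d$, with
\begin{equation}\label{eq:energy}
1\geq\tr(EC_u)\geq d/(2\Lambda^{15}D).
\end{equation}
Moreover, $E\le\tO(1)\,T^{2n_0}C_u$, and so unit vectors $v\in E$ satisfy $|v-\Pi v\Pi|\lesssim1/k$. Let $v_1,\dots,v_d$ be an orthonormal basis of $E$. The operator $\sum v_a^2$ on $V$ is $\tO(n_0^{-1/2})$-invariant and has trace $d$. By $(*)$,
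\[\Big\|\sum_av_a^2\Big\|\le3\Lambda^{12}d/D .\]
We show, in three steps, that the action of a word on most of $E$ is determined by its action on a few vectors.

\smallskip
{\em Step 1: control on average.} Let $v=\sum\pm v_a$, with random signs. By \eqref{eq:hoef}, $\|v\|^2\le\Lambda^{12+o(1)}d/D$, except with probability smaller than any power of $1/\ell$. Take $\Lambda^{61}$ independent copies $v^{(i)}$. By \eqref{eq:hoef} again, we can fix them so that the average of the operators $\ad(v^{(i)})^*\ad(v^{(i)})$ is within $o(\Lambda^{-18}d/D)$ of $\sum_a\ad(v_a)^*\ad(v_a)$. Evaluate both quadratic forms at an orthogonal map $g$ of $V$. As $|g|^2\le D$, we get
\begin{equation}\label{eq:test}
\sum_a|(\Ad g-1)v_a|^2\le\max_i|(\Ad g-1)v^{(i)}|^2+o(\Lambda^{-18}d).
\end{equation}

{\em Step 2: a common almost fixed space.} Put $\delta=D^{-4}$. Let $\mathcal{H}$ be the set of orthogonal maps $g$ such that $\Ad g$ moves every $v^{(i)}$ by at most $\delta^2$. Consider any probability measure on $\mathcal{H}$. Let $T'$ be the averaging operator on $\End(V)$ of the associated lazy symmetric walk. Applying \eqref{eq:test} to products of $1/\delta$ elements, we find that $\tr(E(1-T'^{\,1/\delta}))=o(\Lambda^{-18}d)$. Hence the spectral projection $Q$ of $T'$ for $[1-\delta,1]$ satisfies
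\begin{equation}\label{eq:Q}
0\le Q\le1,\qquad\tr(E(1-Q))\le\tfrac12\Lambda^{-18}d .
\end{equation}
Also, the mean of $\tr((\Ad g-1)Q(\Ad g-1)^*)$ is at most $4\delta D^2$. By the minimax theorem, there is a single $Q$ satisfying \eqref{eq:Q} such that $\|(\Ad g-1)Q\|\le2/D$ for all $g\in\mathcal{H}$.

{\em Step 3: making it invariant.} Put $n=n_0/k$ and $\bar Q=T^nQ$. By \eqref{eq:azuma} and \eqref{eq:hoef}, there are words $g_1,\dots,g_\Lambda$, each moving $E$ by $\tO(k^{-1/2})$, such that the average of the conjugates of $Q$ by the $g_j$ is within $o(1)$ of $\bar Q$. We have $\tr(E(1-\bar Q))\le\Lambda^{-18}d$. Cutting $E(1-\bar Q)E$ in $[1/\Lambda,2/\Lambda]$, we split $E$ into $M^{-1/3}$-invariant subspaces $E'$ and $E''$ with
\[\|(1-\bar Q)|_{E'}\|=o(1),\qquad\dim E''\le\Lambda^{-17}d .\]
If $\Ad g$ moves each of the $\Lambda^{62}$ vectors $(\Ad g_j)v^{(i)}$ by at most $\delta^2$, then $\|(\Ad g-1)\bar Q\|=o(1)$. So $\Ad g$ is within $o(1)$ of the identity on $E'$.

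\smallskip
Words of length at most $M^{1/10}$ take these vectors to within $k^{-1/3}$ of the ball of radius $\sqrt d$ in $E$. The restrictions of such words to $E'$ can therefore be covered by
\[\exp(O(\Lambda^{62}d\log D))\le\exp(\Lambda^{78}D)\]
sets of diameter $o(1)$. By \eqref{eq:thin}, $\tr(E''C_u)\ll d/(\Lambda^{16}D)$. So, by \eqref{eq:energy}, $\tr(E'C_u)\gtrsim1$, and the compression of $\beta$ to $E'$ is a model. Now \eqref{eq:cover} gives $\Lambda^{78}D\gg\ell D/\Lambda$, which is false. This proves Proposition~\ref{prop:stab}. \qed

\section{There are no models}\label{sec:none}
It remains to arrange for the hypotheses of Proposition~\ref{prop:stab} to hold. Take a model of quality $L$ on a space $V^+$ of dimension at most $D$. Let $\beta$ be its cocycle, and $C^+=\E\,\beta(s)\otimes\beta(s)$. Choose scales
\[R\prec M_1\prec M_2\prec\dots\prec M_6\prec L .\]
Let $V$ be obtained by cutting $T^{M_5}C^+$ in $[1/4D,1/2D]$. Since $T$ is positive and fixes the identity operator, $\tr(C^+\,T^{M_5}C^+)\geq1/D$. Hence $\tr(VC^+)\geq1/2D$, and the compression to $V$ is a model of quality $M_5^c$. From now on, $F$ acts on $V$ through this compression, and $C$ and $\lambda$ refer to it.

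\subsection{Subgroups of finite index}
Say that a subgroup $N\le F$ {\em almost fixes} a subspace $W$ if two conditions hold. First, every left coset of $N$ contains a word of length at most $R^3$. Second, every element of $N$ of length at most $3R^3$ moves the unit vectors of $W$ by at most $M_1^{-c}$.

\begin{lem}\label{lem:fixed}
If a subgroup $N$ almost fixes $W\subset V$, then $\dim W\le\Lambda^3$.
\end{lem}
\begin{proof}
In this proof we work in $V^+$. Choose generators by Lemma~\ref{lem:vol} among the elements of $N$ of length at most $3R^3$. By Lemma~\ref{lem:window} and \eqref{eq:count}, their averaging operator has fewer than $\Lambda^3$ orthonormal eigenvectors with $1/M_6\le\|\nabla\xi\|\le M_1^{-c/2}$. If $\dim W>\Lambda^3$, some unit vector of $W$ is orthogonal to all of them. It is then within $o(1)$ of a unit vector $v$ that is $1/M_6$-invariant for these generators.

Write $\approx$ for equality up to $R^{O(1)}/M_6$. For $a\in N$ of length at most $3R^3$ we have $\rho(a)v\approx v$. Hence $\langle\beta(a^q),v\rangle\approx q\langle\beta(a),v\rangle$ for $q\le m$, and so $\langle\beta(a),v\rangle\approx0$ by periodicity.

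Let $g_i$ be shortest coset representatives. Put $v_i=\rho(g_i)v$ and $\psi_i=\langle\beta(g_i),v_i\rangle$. If $s\in S$ and $sg_i\in g_{i'}N$, then
\[\rho(s)v_i\approx v_{i'},\qquad\langle\beta(s),v_{i'}\rangle\approx\psi_{i'}-\psi_i .\]
Let $B$ be the average of the $v_i\otimes v_i$, and $x$ the average of the $\psi_iv_i$. Then $\nabla B(s)\approx0$ and $B\beta(s)\approx x-\rho(s)x$. By \eqref{eq:parts}, $\tr(BC^+)\approx0$. By \eqref{eq:heat}, $\tr(B\,T^{M_5}C^+)$ is negligible as well. But every $v_i$ is within $o(1)$ of $V$, and so $\tr(B\,T^{M_5}C^+)\geq\tr(BV)/4D\geq1/8D$. This is a contradiction.
\end{proof}

Let $N$ be a normal subgroup of $F$, each coset of which contains a word of length at most $R$. Then $N$ has a Schreier basis consisting of words of length at most $2R+1$. An element of $N$ of length $n$ is a word of length at most $n$ in that basis.

\begin{lem}\label{lem:small}
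Let $N$ be as above. Let $W_1,\dots,W_j$ be subspaces of $V$ or of $V\otimes\mathbb{C}$ whose dimensions add up to $O(D/\Lambda^2)$. Suppose that every element of the basis of $N$ moves each $W_i$ by at most $M_1^{-1/2}$. Then a single subgroup almost fixes all the $W_i$. If $N=F$, it can be taken to be normal, with coset representatives of length at most $R$.
\end{lem}
\begin{proof}
The direct sum of the compressions of $N$ to the $W_i$ is $M_1^c$-periodic. Let $R\prec R'\prec M_1$. By \eqref{eq:count}, the words of length at most $R'$ in the basis fall into at most $\exp(D\ell^{1+o(1)}/\Lambda^2)$ classes. By minimality, Lemma~\ref{lem:close} applies with the scales $R\prec R'$. Take the kernel of the homomorphism that it provides.
\end{proof}

\subsection{Choice of a subgroup and of a scale}
Put $\theta_j=e^{\Lambda j}/M_1$. Let $j\le\Lambda^3$ be maximal such that $V$ has a $\theta_j$-invariant subspace $W_0$ of dimension $j$. Let $\Pi_0$ be the projection onto $W_0^\perp$. We claim that every $1/M_1$-invariant operator $B$ with $0\le B\le1$ and $\tr B\geq1$ satisfies
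\begin{equation}\label{eq:flat}
\|\Pi_0B\Pi_0\|\le2\Lambda^2(\tr B)/D .
\end{equation}
Otherwise, by cutting $\Pi_0B\Pi_0$, we could enlarge $W_0$ to a $\theta_{j+1}$-invariant subspace of dimension at most $2D/\Lambda^2$. By Lemmas~\ref{lem:small} and~\ref{lem:fixed}, its dimension would be at most $\Lambda^3$, contrary to the choice of $j$.

By Lemma~\ref{lem:small}, $W_0$ is almost fixed by a normal subgroup $N$ with coset representatives $g_i$ of length at most $R$. Choose elements of its Schreier basis by applying Lemma~\ref{lem:vol} to $V\oplus\End(V)$. Let $S_N$ consist of these elements and their inverses.

\begin{lem}\label{lem:hyp}
For some $M\in[M_2,M_2^2]$, the linear action of $S_N$ on $V$ satisfies (i), (ii) and (iii) of Proposition~\ref{prop:stab}. Its averaging operator has $O(\Lambda^{12})$ eigenvalues $\geq1-M_1^{-2}$ on $\End(V)$.
\end{lem}
\begin{proof}
In this proof, invariance refers to $S_N$ unless we say otherwise.

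Split $V\otimes\mathbb{C}$, one piece at a time, into $j$ non-zero mutually orthogonal $\theta_j$-invariant subspaces. We cannot reach $j=\Lambda^6$. If we did, the sum of the $\Lambda^3+1$ smallest pieces would be almost fixed by a subgroup, by Lemma~\ref{lem:small}. Taking real and imaginary parts, we would contradict Lemma~\ref{lem:fixed}.

When we stop, no piece can be split by cutting. So the compression $\rho_i$ to the $i$-th piece satisfies $\|\nabla B\|\geq e^{\Lambda/2}\theta_j|B|$ for all operators $B$ of trace zero. Put $n=e^{-\Lambda/2}\theta_j^{-2}$. Then $\E|\tr\rho_i(X_n)|^2\le2$, this being the trace of $T^n$ on the endomorphisms of the piece. The identity map, regarded as a map from $\bigoplus\rho_i$ to $\rho$, is $\tO(\theta_j)$-invariant. So, by \eqref{eq:heat}, $\E|\tr\rho(X_n)-\sum_i\tr\rho_i(X_n)|^2=o(1)$. Thus the trace of $T^n$ on $\End(V)$ is $O(j^2)$. This proves the last assertion.

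The $1/M_1$-invariant unit eigenvectors in $V$ span a space that is almost fixed by $N$. Its dimension is at most $\Lambda^3$, which gives (ii). Each of the $O(\Lambda^{12})$ eigenvalues we have counted excludes from (i) an interval of values of $\log M$ of length $4\ell/\Lambda^{14}$. Hence we can choose $M$ satisfying (i).

For (iii), put $\theta=\sqrt{k/M}$. Let $P\subset V$ be a non-zero $\theta$-invariant subspace of dimension at most $D/\Lambda^{12}$. We will show that all its unit vectors are $\tO(\theta)$-invariant, so that $P$ cannot lie in $W^\perp$.

The average $B$ of the projections onto the $g_iP$ is $1/M_1$-invariant under $S$. By \eqref{eq:flat}, $\|\Pi_0B\Pi_0\|\le2\Lambda^{-10}$. Suppose that a unit vector $v\in P$ has $|\Pi_0v|\geq1/2$. The vectors $\Pi_0g_iv$ have norm at least $1/3$, and the mean square of their inner products is at most $2\Lambda^{-10}$. Choosing at random, we find $\Lambda^3+1$ of them whose Gram matrix is at least $1/10$. By Lemma~\ref{lem:small}, applied to the corresponding spaces $g_iP$, the span of the corresponding vectors $g_iv$ is almost fixed by a subgroup. This contradicts Lemma~\ref{lem:fixed}.

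Therefore $|(1-\Pi_0)v|\geq|v|/2$ on $P$. Let $s\in S_N$, and let $v\in P$ be a unit vector. Write $sv-v=v'+\tO(\theta)$ with $v'\in P$. Since $\|(1-\Pi_0)(s-1)\|\le M_1^{-c}$, we have $|v'|\ll M_1^{-c}$. Thus $\|(s-1)|_P\|\ll M_1^{-c}$. Now \eqref{eq:second}, applied to $v$ and $v'/|v'|$, gives $|v'|\le\frac12|sv-v|+\theta$. Hence $|sv-v|\lesssim\theta$, as claimed.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:none}]
Take $P$ from Lemma~\ref{lem:dense}, applied to the model on $V$ with $n=M_3$. By minimality, $\dim P>D/\Lambda$. Hence
\begin{equation}\label{eq:last}
\tr(PC)\geq\tfrac12\lambda(M_3)\dim P\geq1/(2\Lambda).
\end{equation}

The projection $P$ is $M_3^{-1/3}$-invariant under $S_N$. Expand it in orthonormal symmetric eigenvectors $Z$ of the averaging operator of $S_N$, with eigenvalues $1-\gamma$. Those with $\gamma\geq M_3^{-1/2}$ contribute a negligible amount. There are $O(\Lambda^{12})$ with $M_4^{-2}\le\gamma<M_3^{-1/2}$. By Lemma~\ref{lem:hyp} and Proposition~\ref{prop:stab}, each of these has
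\[|\langle P,Z\rangle|\le|P|\,|\Pi Z\Pi|+|P-\Pi P\Pi|\ll D^{3/8}.\]
So $P$ is within $D^{2/5}$ of an operator that is $2/M_4$-invariant under $S_N$. Average the conjugates of that operator by the $g_i$. We obtain an operator within $2D^{2/5}$ of $P$ that is $R^{O(1)}/M_4$-invariant under $S$. Returning to the walk on $S$, we see from \eqref{eq:heat} that
\[|T^{M_4}P-P|\le5D^{2/5}.\]

Let $C'=T^{M_1}C$. Then $|C'|^2\le\lambda(M_1)\le\Lambda/D$, and $\tr(PC')$ differs negligibly from $\tr(PC)$. Therefore
\[\lambda(M_4)\dim P\geq\tr\big((T^{M_4}P)\,C'\big)\geq\tr(PC)-6\sqrt\Lambda\,D^{-1/10}.\]
By \eqref{eq:last}, $\lambda(M_4)\geq\lambda(M_3)/3$. This contradicts Corollary~\ref{cor:spread}.
\end{proof}

\section{The main theorem and further consequences}\label{sec:conc}
\begin{proof}[Proof of the key proposition]
Suppose it fails for some $a$. Then for every $j$ there are $G$, $A$ and $r$ such that $|A_r|\le\exp((\log r)^a)$, all elements of $A_r$ have order at most $r^{1/j}$, and $A_r\ne G$. Necessarily $r\geq2^j$. Put
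\[m=\big\lceil\max\big(r^{1/j},e^{\sqrt{\log r}}\big)\big\rceil .\]
Then $m\to\infty$, $(\log r)/\ell\to\infty$ and $\log|A_r|\le\ell^{2a}$. Choose scales $M\prec L\le r$. Call two words in $A$ equivalent if they are equal in $G$. By Theorem~\ref{thm:none} and Lemma~\ref{lem:close}, $A_{M+1}=A_M$. Hence $A_M=G$, a contradiction.
\end{proof}

In a doubly transitive group, the first hypothesis of the key proposition follows from the second.

\begin{lem}\label{lem:split}
Let $b\geq1$, and let $n$ be large in terms of $b$. Let $A$ generate a $2$-transitive group of degree $n$, and let $r\geq n^7$. If $|A_r|>\exp((\log n)^9)$, then $A_{nr}$ contains an element of order greater than $n^b$.
\end{lem}
\begin{proof}
Put $t=\lfloor(\log n)^3\rfloor$ and $\epsilon=1/(4t)$. Choose points $x_1,x_2,\dots$, for as long as possible, so that the elements of $A_{4r}$ fixing $x_1,\dots,x_{i-1}$ take $x_i$ to at least $(1-\epsilon)n$ places.

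Suppose that we stop with a set $X$ of fewer than $t$ points. Call a pair $(x,y)$ of distinct points {\em separated} if no element of $A_{4r}$ fixing $X$ pointwise takes $x$ to $y$. A proportion at least $\epsilon$ of the pairs are separated. The lazy random walk on a minimal generating subset of $A$ is nearly uniform on ordered pairs after $n^7$ steps (see \cite[\S4]{HS}). So it takes any given pair to a separated pair with probability at least $\epsilon/2$. Hence there are $g_1,\dots,g_J\in A_r$, with $J\ll t\log n$, such that every pair is taken to a separated pair by some $g_j$.

Let $h\in A_{2r}$ fix $\bigcup_jg_j^{-1}X$ pointwise. Then $g_jhg_j^{-1}$ fixes $X$ pointwise and takes $g_jx$ to $g_jhx$, for all $j$ and $x$. It follows that $h=1$. Thus $|A_r|\le n^{tJ}=\exp(O((\log n)^8))$, contrary to assumption.

So we obtain $t$ points. The tuple $(x_1,\dots,x_t)$ has at least $(1-\epsilon)^tn^t>n^t/2$ images under $A_{4rt}$. Let $\pi\in\Sym(t)$ have a cycle of each prime length up to $(b+1)\log n$. Its order exceeds $n^b$, by the prime number theorem. By the pigeonhole principle, two of the images differ by the permutation $\pi$ of the coordinates. Hence some element of $A_{8rt}$ preserves $\{x_1,\dots,x_t\}$ and induces $\pi$ on it.
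\end{proof}

\begin{thm}\label{thm:dich}
For every $b\geq1$ there is a $C$ such that the following holds. If $A$ generates a $2$-transitive group $G$ of degree $n$, then either $A_{n^C}=G$, or $A_{n^C}$ contains an element of order greater than $n^b$.
\end{thm}
\begin{proof}
We may assume that $n$ is large. Let $c$ be given by the key proposition for $a=9$, and put $r=n^{\max(7,b/c)}$. Suppose that all elements of $A_{nr}$ have order at most $n^b$. By Lemma~\ref{lem:split}, $|A_r|\le\exp((\log r)^9)$. By the key proposition, $A_r=G$.
\end{proof}

We use the following theorem of Bamberg, Gill, Hayes, Helfgott, Seress and Spiga \cite{BGH}, which extends that of Babai, Beals and Seress \cite{BBS}: if a set of generators of $\Alt(n)$ or $\Sym(n)$ contains a non-trivial element moving at most $0.63n$ points, then its Cayley graph has diameter $n^{O(1)}$.

\begin{proof}[Proof of the Main Theorem]
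Let $G$ be alternating or symmetric. We may assume that it acts naturally, since this does not increase $n$. By Theorem~\ref{thm:dich}, we may assume that some $g\in A_{n^C}$ has order $N>n^4$.

We now follow \cite{BS87}. Write $N=\prod p^{a_p}$. The element $g^{N/p}$ moves a point if and only if $p^{a_p}$ divides the length of its cycle. For each point, the product of these prime powers is at most $n$. Averaging over $p$ with weights $\log p^{a_p}$, we see that some $g^{N/p}$ moves at most $n\log n/\log N\le n/4$ points. Part (a) follows from the theorem just quoted.

By the classification of finite simple groups, it remains to treat groups of Lie type, since finitely many groups may be ignored. Let $G$ have rank $d$ over $\mathbb{F}_q$. Then $n\geq q^{cd}$ for an absolute $c>0$ (see \cite[\S\S5.2--5.3]{KL}). Also, $G$ is a section of $\GL_{O(d)}(\mathbb{F}_{q^{O(1)}})$. Hence its elements have order $n^{O(1)}$, and $\log|G|\ll(\log n)^2$. Apply the key proposition with $a=3$ and $r$ a sufficiently large fixed power of $n$.
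\end{proof}

\begin{cor}[of the main theorem]\label{cor:trans}
Let $G\le\Sym(n)$ be transitive, and let $\theta\geq1$. Suppose that, for each composition factor $\Alt(d)$ of $G$ with $d\geq5$, all connected Cayley graphs of $\Alt(d)$ have diameter at most $d^\theta$. Then $\diam(\Gamma(G,A))\le n^{O(\theta)}$ for every set of generators $A$ of $G$, where the implied constant is absolute.
\end{cor}
\begin{proof}
Let $\mu(H)$ be the least degree of a faithful permutation representation of $H$. By \cite[Cor.~1.5]{EMST}, if $\theta'\geq1$ and all connected Cayley graphs of every non-abelian composition factor $H$ of $G$ have diameter at most $\mu(H)^{\theta'}$, then $\diam(\Gamma(G,A))\ll n^{32+7\theta'}$. By part (b) of the main theorem, we may take $\theta'=O(\theta)$.
\end{proof}

Finally, we describe the sets of generators for which the conjecture is left open here.

\begin{cor}[of Theorem~\ref{thm:dich}]\label{cor:left}
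For every integer $b\geq1$ there is a $C$ such that the following holds. Let $A$ generate $G=\Alt(n)$ or $\Sym(n)$. Then $\diam(\Gamma(G,A))\le n^C$, unless $A_{n^C}$ contains a permutation in which no $b$ cycle lengths together account for $0.37n$ points or more.
\end{cor}
\begin{proof}
Let $g$ be a short word of order greater than $n^b$, as in Theorem~\ref{thm:dich}. Suppose that its cycles of lengths $l_1,\dots,l_b$ cover at least $0.37n$ points. Then $g^{l_1\cdots l_b}$ is a non-trivial word of polynomial length that moves at most $0.63n$ points. Apply the theorem of \cite{BGH}.
\end{proof}

\begin{thebibliography}{HMPQ}
\bibitem[Ba]{Ba} L. Babai, On the order of doubly transitive permutation groups, {\em Invent. Math.} {\bf 65} (1982).
\bibitem[BBS]{BBS} L. Babai, R. Beals and \'A. Seress, On the diameter of the symmetric group: polynomial bounds, {\em Proc. 15th ACM--SIAM Symposium on Discrete Algorithms}, 2004.
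\bibitem[BH]{BH} L. Babai and T. P. Hayes, Near-independence of permutations and an almost sure polynomial bound on the diameter of the symmetric group, {\em Proc. 16th ACM--SIAM Symposium on Discrete Algorithms}, 2005.
\bibitem[BS1]{BS87} L. Babai and \'A. Seress, On the degree of transitivity of permutation groups: a short proof, {\em J. Combin. Theory Ser. A} {\bf 45} (1987).
\bibitem[BS2]{BS92} L. Babai and \'A. Seress, On the diameter of permutation groups, {\em European J. Combin.} {\bf 13} (1992).
\bibitem[BGH+]{BGH} J. Bamberg, N. Gill, T. P. Hayes, H. A. Helfgott, \'A. Seress and P. Spiga, Bounds on the diameter of Cayley graphs of the symmetric group, {\em J. Algebraic Combin.} {\bf 40} (2014).
\bibitem[BDKY]{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, {\em Ann. Probab.} {\bf 43} (2015).
\bibitem[BGT1]{BGT1} E. Breuillard, B. Green and T. Tao, Approximate subgroups of linear groups, {\em Geom. Funct. Anal.} {\bf 21} (2011).
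\bibitem[BGT2]{BGT2} E. Breuillard, B. Green and T. Tao, The structure of approximate groups, {\em Publ. Math. IH\'ES} {\bf 116} (2012).
\bibitem[EMST]{EMST} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, Diameter bounds for arbitrary finite groups and applications, preprint, arXiv:2604.15303.
\bibitem[EK]{EK} A. Erschler and A. Karlsson, Homomorphisms to $\mathbb{R}$ constructed from random walks, {\em Ann. Inst. Fourier} {\bf 60} (2010).
\bibitem[EO]{EO} A. Erschler and N. Ozawa, Finite-dimensional representations constructed from random walks, {\em Comment. Math. Helv.} {\bf 93} (2018).
\bibitem[Gr]{Gr} M. Gromov, Groups of polynomial growth and expanding maps, {\em Publ. Math. IH\'ES} {\bf 53} (1981).
\bibitem[HMPQ]{HMPQ} Z. Halasi, A. Mar\'oti, L. Pyber and Y. Qiao, An improved diameter bound for finite simple groups of Lie type, {\em Bull. London Math. Soc.} {\bf 51} (2019).
\bibitem[He]{He} H. A. Helfgott, Growth and generation in $\SL_2(\mathbb{Z}/p\mathbb{Z})$, {\em Ann. of Math.} {\bf 167} (2008).
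\bibitem[HS]{HS} H. A. Helfgott and \'A. Seress, On the diameter of permutation groups, {\em Ann. of Math.} {\bf 179} (2014).
\bibitem[Hr]{Hr} E. Hrushovski, Stable group theory and approximate subgroups, {\em J. Amer. Math. Soc.} {\bf 25} (2012).
\bibitem[KL]{KL} P. Kleidman and M. Liebeck, {\em The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.
\bibitem[Kle]{Kl} B. Kleiner, A new proof of Gromov's theorem on groups of polynomial growth, {\em J. Amer. Math. Soc.} {\bf 23} (2010).
\bibitem[Oz]{Oz} N. Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 51} (2018).
\bibitem[PS]{PS} L. Pyber and E. Szab\'o, Growth in finite simple groups of Lie type, {\em J. Amer. Math. Soc.} {\bf 29} (2016).
\bibitem[ST]{ST} Y. Shalom and T. Tao, A finitary version of Gromov's polynomial growth theorem, {\em Geom. Funct. Anal.} {\bf 20} (2010).
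\bibitem[Tr]{Tr} J. A. Tropp, User-friendly tail bounds for sums of random matrices, {\em Found. Comput. Math.} {\bf 12} (2012).
\end{thebibliography}
\end{document}
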